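# Non-round embedded self-shrinking spheres in $\mathbb R^8$ and $\mathbb R^{14}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brendle proved that an embedded self-shrinking $2$-sphere in $\mathbb R^3$ is round, and the same has been conjectured in every dimension. We disprove this conjecture by constructing smooth, embedded, non-round self-shrinking spheres $S^7\subset\mathbb R^8$ and $S^{13}\subset\mathbb R^{14}$. They are generalized rotational hypersurfaces, invariant under $SO(4)$ and $G_2$ respectively.

## 1. Introduction

A hypersurface $\Sigma^n\subset\mathbb R^{n+1}$ is a *self-shrinker* if its mean curvature satisfies $H=\langle X,\nu\rangle$. Then $\sqrt{-2t}\,\Sigma$ is a mean curvature flow, and such flows model the singularities of general ones [Hu]. The basic example is the round sphere of radius $\sqrt n$.

**Conjecture.** *An embedded self-shrinker in $\mathbb R^{n+1}$ diffeomorphic to $S^n$ is the round sphere.*

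This holds for $n=1$ by Abresch–Langer [AL], and for $n=2$ by Brendle [Br], who thereby answered a question of Ilmanen. In all dimensions it holds if $H\ge0$ (Huisken [Hu]) or if $\Sigma$ is $O(n)$-invariant (Kleene–Møller [KM]). For $n\geq3$ it was recorded as open in 2026 by Cheng, Lai and Wei [CLW].

Non-round examples were known after dropping one hypothesis. There are immersed shrinking spheres [Dr, DK], embedded shrinkers of the form $S^1\times M$ [An, Mc, Ri], and embedded spheres solving $H=\langle X,\nu\rangle+\text{const}$ for certain nonzero constants [CLW].

We show that the conjecture is false.

**Theorem.** *Let $G=SO(4)$ act on $\mathbb R^8$ by the isotropy representation of $G_2/SO(4)$, or let $G=G_2$ act on $\mathbb R^{14}$ by the adjoint representation. In each case there is a smooth, embedded, $G$-invariant self-shrinker that is diffeomorphic to the standard sphere and is not round. Its mean curvature changes sign.*

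Thus a mean curvature flow of embedded spheres can remain smooth until it disappears at a point without becoming round. We do not decide the conjecture in the remaining dimensions.

**Method.** Generalized rotational hypersurfaces are generated by curves in a two-dimensional orbit space. Hsiang used them to construct immersed spheres of constant mean curvature [Hs1]. Kenmotsu and Nagasawa [KN, Na] solved the singular initial value problem for prescribed mean curvature by a contraction argument, which we also use. The idea of closing up a curve that oscillates about a minimal cone comes from Hsiang's work on minimal hyperspheres in spheres [Hs2]; see [To, QWZ] for the later history of that problem.

The difficulty for shrinkers is that the curve selected by a shooting argument may escape to infinity instead of closing up. We exclude this for curves that cross the cone three times. A curve starting on the boundary of the orbit space makes its first crossing at a large angle (§5). An escaping curve must make that crossing at a smaller angle (§6).

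The only non-elementary numerical input is the value and derivative of a Kummer function at one point in each dimension. No numerical integration of the nonlinear equation is used.

## 2. Profile curves

Throughout,
$$m\in\{1,2\},\qquad n=6m+1,\qquad \lambda=36m .$$

We use the following standard facts about the two actions ([HL]; see [Ri, §2]). The unit sphere $S^n$ contains two singular orbits $V_-$ and $V_+$, of codimension $m+1$ and at distance $\pi/6$ from each other. Let $\theta=\operatorname{dist}(\cdot,V_-)$. The other orbits are the level sets of $\theta$ with $0<\theta<\pi/6$. They are tubes about both $V_-$ and $V_+$, with volume proportional to $\sin^m6\theta$. Normal geodesics identify $S^n\setminus(V_-\cup V_+)$ with $\mathcal O\times(0,\pi/6)$, where $\mathcal O$ is a principal orbit.

For $X\neq0$ put
$$\tau=\log|X|,\quad x=|X|^2,\quad \psi=6\theta(X/|X|)-\frac\pi2,\quad D=n-x,\quad \mu=x^{n/2}e^{-x/2}.$$
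We call the lines $\psi=\pm\pi/2$ the *walls*. **We label points by their $x$-coordinate, but a prime always means $d/d\tau$.** Thus $x'=2x$ and $\mu'=D\mu$.

Shrinkers are the critical points of $\int e^{-|X|^2/2}$. So a curve between the walls generates a shrinker exactly when it is a geodesic of $(\mu\cos^m\psi)^2(d\tau^2+d\theta^2)$. Let $\sigma$ be arc length for $d\tau^2+d\theta^2$, and let $\alpha$ be the angle of the curve with the $\tau$-axis. The geodesic equations are
$$\tau_\sigma=\cos\alpha,\qquad \psi_\sigma=6\sin\alpha,\qquad \alpha_\sigma=-D\sin\alpha-6m\tan\psi\cos\alpha. \tag{1}$$
They are invariant under $(\psi,\alpha)\mapsto(-\psi,-\alpha)$. Two solutions are the round sphere $x\equiv n$ and the minimal cone $\psi\equiv0$. The function $Y=\cos\alpha\cos^m\psi$ satisfies
$$Y_\sigma=D\sin^2\alpha\cos^m\psi,\qquad (\mu Y)_\sigma=\mu D\cos^m\psi. \tag{2}$$
Where $\theta$ increases, the function $c=\cos\alpha$ therefore satisfies
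$$(c\sin^m6\theta)_\theta=D\sqrt{1-c^2}\,\sin^m6\theta,\qquad \tau_\theta=\frac{c}{\sqrt{1-c^2}}. \tag{3}$$

**Lemma 1.** (a) *For each $a>0$, system (3) has a unique solution near $\theta=0$ with $x(0)=a$ and $c(0)=0$. It depends smoothly on $a$ and generates a smooth radial graph over a neighborhood of $V_-$.*

(b) *Suppose that along a solution of (1), $\psi$ tends strictly monotonically to $\pm\pi/2$ and $x$ has a finite positive limit. Then this end of the curve generates a smooth radial graph over a neighborhood of $V_\pm$.*

*Proof.* Write (3) as
$$c(\theta)=\frac1{\sin^m6\theta}\int_0^\theta (n-e^{2\tau})\sqrt{1-c^2}\,\sin^m6t\,dt,\qquad \tau(\theta)=\tfrac12\log a+\int_0^\theta\frac{c\,dt}{\sqrt{1-c^2}}.$$
For $\theta_0$ small, locally uniformly in $a$, the right sides define a contraction on continuous pairs on $[0,\theta_0]$ with $|c|\le\frac12$ and $|\tau-\frac12\log a|\le1$. This gives existence, uniqueness and smooth dependence.

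The first formula shows that $c\in C^1[0,\theta_0]$. Hence $\tau\in C^2[0,\theta_0]$ and $\tau_\theta(0)=0$, so the radial graph is $C^2$ across $V_-$. It satisfies the shrinker equation everywhere by continuity, and is smooth by elliptic regularity.

In (b) we have $Y\to0$. Integrating (3) from the wall gives the same first formula, with $\theta$ replaced by the distance to that wall. Thus $c\to0$, and the argument for (a) applies. ∎

For $0<a<n$, the solution in (a) has $c>0$ for small $\theta>0$. Let $\gamma_a$ be its maximal continuation with $|\alpha|,|\psi|<\pi/2$. It is a graph $\psi(\tau)$ satisfying
$$\psi'=6\tan\alpha,\qquad \alpha'=-D\tan\alpha-6m\tan\psi. \tag{4}$$
By (2), $Y$ increases while $x<n$ and decreases when $x>n$. In particular $\gamma_a$ reaches $x=n$.

Put
$$w=\sin\psi,\qquad v=6\sin\alpha\cos\psi,\qquad K=\frac1{\cos\alpha},\qquad L=\frac1m\Big(K+\frac{m-1}K\Big).$$
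Then $1\le L\le K$, and (4) becomes
$$w'=Kv,\qquad v'=-Dv-\lambda Lw. \tag{5}$$
Since $\gamma_a$ is not the cone, $(w,v)\ne(0,0)$. Write $\sqrt\lambda\,w=\rho\sin\varphi$ and $v=\rho\cos\varphi$, with $\rho>0$ and with $\varphi=-\pi/2$ at the starting wall. Then
$$\begin{aligned}\varphi'&=\sqrt\lambda\,\kappa+D\sin\varphi\cos\varphi,\qquad \kappa:=K\cos^2\varphi+L\sin^2\varphi\in[1,K],\\ (\log\rho)'&=-D\cos^2\varphi+\sqrt\lambda\,(K-L)\sin\varphi\cos\varphi.\end{aligned} \tag{6}$$
The angle $\varphi$ crosses multiples of $\pi/2$ only upward, and transversally. The $j$-th zero $x_j$ of $\psi$ occurs at $\varphi=(j-1)\pi$, and the $j$-th critical point at $\varphi=(j-\frac12)\pi$. Let $N(a)$ be the number of critical points of $\psi$ on $\gamma_a$.

Setting $K=L=1$ gives the linearization at the cone:
$$g''+Dg'+\lambda g=0. \tag{7}$$
For a solution $g$ of (7), we define $\rho_g$ and $\varphi_g$ in the same way from $(w,v)=(g,g')$.

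## 3. The shooting argument

The following proposition is proved in §§4–6.

**Proposition 2 (no escape).** *If $\gamma_a$ has three zeros and exactly two critical points, then $x$ is bounded on $\gamma_a$.*

We first deduce the theorem from it.

**Lemma 3.** *A zero of $\psi$ that is followed by a critical point has $x<2n+5$.*

*Proof.* Suppose $x\ge2n+5$ at a zero. By symmetry assume $\alpha>0$ there. As long as $0\le\psi\le\alpha$,
$$(\alpha-\psi)'=(x-n-6)\tan\alpha-(n-1)\tan\psi\ge(x-2n-5)\tan\alpha\ge0.$$
So $\alpha>\psi\geq0$ persists, and $\alpha$ does not vanish again. ∎

**Lemma 4.** *$N(a)\ge3$ for small $a$, and $N(a)\le1$ for $a$ close to $n$.*

*Proof.* While $x\le n$, (6) gives $\varphi'\ge\sqrt\lambda-n/2>0$. This part of $\gamma_a$ has $\tau$-length $\frac12\log(n/a)$, which proves the first claim.

Suppose that $N(a)\ge2$ along a sequence $a=n-\varepsilon\uparrow n$. The solution with $a=n$ is the round sphere. So on each interval $[0,\theta_1]$ with $\theta_1<\pi/6$, our solutions are eventually graphs over $\theta$, with $\alpha\to\pi/2$ and $(x-n)/\varepsilon\to J$. Linearizing (3) gives
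$$(\sin^m6\theta\,J_\theta)_\theta+2n\sin^m6\theta\,J=0,\qquad J(0)=-1,\quad J_\theta(0)=0.$$
These graphs contain no critical point of $\psi$, so they are initial parts of $\gamma_a$. Hence $J$ is nondecreasing.

We claim that $J\to+\infty$ as $\theta\to\pi/6$. Otherwise $J$ is bounded and $\sin^m6\theta\,J_\theta$ has a limit. This limit is zero, because $\sin^{-m}6\theta$ is not integrable. The function $w=-\cos6\theta$ solves the same equation as $J$ with $36(m+1)$ in place of $2n$. Integration by parts gives
$$\int_0^{\pi/6} J_\theta w_\theta\sin^m6\theta=2n\int_0^{\pi/6} Jw\sin^m6\theta=36(m+1)\int_0^{\pi/6} Jw\sin^m6\theta .$$
All three expressions must vanish. Since $J_\theta\ge0$ and $w_\theta>0$, $J$ is constant, contrary to its equation. This proves the claim.

By (2), integration from the wall to the second zero gives
$$\int\mu\,(n-x)\cos^m\psi\,d\sigma=\mu Y(x_2)>0.$$
Fix $\theta_1$ near $\pi/6$ and take $\varepsilon$ small. The part where $x<n$ contributes at most $\varepsilon\mu(n)$. Beyond the initial graph, $x-n\ge\varepsilon J(\theta_1)/2$. After the first critical point, $\psi$ descends through $[0,\pi/3]$ along an arc of length at least $\pi/18$. On that arc $\cos^m\psi\ge\frac14$, and $\mu\ge\mu(2n+5)$ by Lemma 3. If $J(\theta_1)$ is large enough, the integral is negative, a contradiction. ∎

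**Lemma 5.** *If $a_j\to a\in(0,n)$ and $N(a_j)\ge3$, then $\gamma_a$ has at least three zeros.*

*Proof.* Fix a small $\theta_0$, and consider the arc of $\gamma_{a_j}$ from its first passage through $\theta=\theta_0$ to its third zero $x_{3,j}$. By Lemma 3, $x_{3,j}<2n+5$. Each arc consists of three monotone pieces, so their $\sigma$-lengths are bounded. On the parts where $x\le n$ we have $Y\ge\delta$, for some $\delta>0$ independent of $j$.

Suppose that $Y(x_{3,j})\to0$ along a subsequence. We may assume $x_{3,j}\to\bar x\ge n$.

If $\bar x=n$, then (2) shows that $\mu Y$ changes by $o(1)$ between $x=n$ and $x_{3,j}$, which is impossible.

If $\bar x>n$, the data at the third zero converge to $(x,\psi,\alpha)=(\bar x,0,\pi/2)$, where $(\cos\alpha)_\sigma=D<0$. Then $\gamma_{a_j}$ ends just after its third zero and $N(a_j)=2$, which is also impossible.

Hence $Y$ has a positive lower bound on all the arcs. They stay in a compact subset of $\{|\alpha|,|\psi|<\pi/2\}$ and subconverge to an arc of $\gamma_a$ ending at $\varphi=2\pi$. ∎

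*Proof of the Theorem.* The set $\{a:N(a)\ge3\}$ is open. By Lemma 4 it has a component $(0,a_*)$ with $a_*<n$. By Lemma 5, $\gamma_{a_*}$ has three zeros and exactly two critical points. On its last arc $\psi$ is positive and increasing. By Proposition 2, $x$ has a finite limit there.

Suppose that $\psi$ tends to a limit less than $\pi/2$. Then the solution of (1) continues past the endpoint, at which $\cos\alpha=0$. At that point $(\cos\alpha)_\sigma=D$, and $D\neq0$ because the curve is not the round sphere. By transversality $N(a)=2$ for all $a$ near $a_*$, a contradiction.

Thus $\gamma_{a_*}$ joins the two walls. It is a simple arc, since $x$ is strictly increasing. By Lemma 1 it generates a smooth closed embedded shrinker $\Sigma$.

Parametrize the arc regularly as $(\tau(t),\theta(t))$, $0\le t\le\pi/6$, with $\theta(t)=t$ near both ends. Using $S^n\setminus(V_-\cup V_+)=\mathcal O\times(0,\pi/6)$, consider
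$$(p,t)\longmapsto e^{\tau(t)}\cdot(p,\theta(t)).$$
Near $V_\pm$ this is the standard parametrization of a smooth radial graph. It therefore extends to a diffeomorphism $S^n\to\Sigma$.

Finally, for one choice of normal, $H=\langle X,\nu\rangle=|X|\sin\alpha$. This changes sign at the two critical points, so $\Sigma$ is not round. ∎

## 4. The linear equation

If $g$ solves (7), then $W=\sqrt\mu\,g$ solves $W''+QW=0$, where
$$Q=\lambda+x-\frac{D^2}4=\lambda-\frac{n^2}4+\frac{x(2n+4-x)}4.$$
The function $Q$ increases to its maximum $Q_*=\lambda+n+1$ and then decreases. By Sturm comparison, the $x$-coordinates of consecutive zeros of $g$ have ratio at least $e^{2\pi/\sqrt{Q_*}}$, which exceeds the number $\Lambda$ below. We fix these constants:

| $m$ | $n$ | $\lambda$ | $Q_*$ | $\Lambda$ | $x_-$ | $x_+$ | $P$ |
|---|---|---|---|---|---|---|---|
| 1 | 7 | 36 | 44 | 2.578 | 1.15 | 10.52 | 3.353 |
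| 2 | 13 | 72 | 86 | 1.969 | 4.06 | 18.5 | 2.002 |

Let $y=x/2$, $\omega=\frac14\sqrt{4\lambda-n^2}$ and $s=-\frac n4+i\omega$. Factoring out $y^s$ turns (7) into Kummer's equation with parameters $(s,1+2i\omega)$. Let $M$ and $U$ denote its standard solutions. By the connection formula [DLMF, 13.2.42],
$$f:=y^s\,U(s,1+2i\omega,y)=2\operatorname{Re}\big(Cy^sM(s,1+2i\omega,y)\big),\qquad C=\frac{\Gamma(-2i\omega)}{\Gamma(\bar s)}.$$
This is a real solution of (7), with $f\to1$ and $f'\to0$ as $x\to\infty$ [DLMF, §13.7].

**Lemma 6.** *The three largest zeros $\xi_1<\xi_2<\xi_3$ of $f$ satisfy*
$$\xi_1>x_-,\qquad 0<f'(\xi_1)<P,\qquad \xi_3>n.$$
*Moreover $f>0$ and $f'>0$ for $x>\xi_3$.*

*Proof.* We evaluate $f$ and $f'=2\operatorname{Re}\big(2Cy^s(sM+yM_y)\big)$ at one point. We have $M=\sum_{j\ge0}t_j$ and $yM_y=\sum jt_j$, where
$$t_0=1,\qquad t_{j+1}=\frac{(s+j)\,y}{(1+2i\omega+j)(j+1)}\,t_j .$$
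Since $|t_j|\le y^j/j!$, sixteen terms give both sums to within $10^{-6}$ at the points below. The constant $C$ is evaluated by Stirling's series [DLMF, §5.11]. Each real and imaginary part in the following table is correct to within $10^{-5}$.

| | $m=1,\ x=1.155$ | $m=2,\ x=4.064$ |
|---|---|---|
| $2Cy^s$ | $-0.11896-0.47721i$ | $-0.10427-0.04399i$ |
| $M$ | $1.23737+0.30836i$ | $0.91719+2.17193i$ |
| $yM_y$ | $0.23664+0.36503i$ | $-1.36672+2.92097i$ |

At these points, therefore, $|f|<2\cdot10^{-4}$, and $f'$ lies in $(3.348,3.349)$ and $(1.997,1.999)$ respectively. By the equation for $\varphi_f$, there is a zero $\xi_1$ within $\tau$-distance $1.1\cdot10^{-4}$. Since $|D|<9$ there, $\rho_f$ changes by a factor less than $1.001$ over that distance. This gives $\xi_1>x_-$ and $0<f'(\xi_1)<P$.

It remains to count the larger zeros. Their number is even, because $f'(\xi_1)>0$ and $f\to1$. It is positive by Sturm comparison, because $Q\ge4\omega^2$ on $(0,2n+4]$ and $\xi_1e^{\pi/\omega}<2n+4$.

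There is no zero with $x\ge n+2\sqrt\lambda$. After such a zero, $z=f'/f$ would stay above $\sqrt\lambda$, since $z'=-z^2+(x-n)z-\lambda$, and $f$ would be unbounded. As $\Lambda^3x_->n+2\sqrt\lambda$, there are exactly two larger zeros.

Finally, $\xi_3>\Lambda^2x_->n$, and $\mu f'=\lambda\int_\tau^\infty\mu f\,d\tau>0$ for $x\ge\xi_3$. ∎

**Lemma 7.** *For $\zeta\in[\xi_3,x_+]$, let $g_\zeta$ solve (7) with*
$$g_\zeta(\zeta)=0,\qquad \mu(\zeta)g_\zeta'(\zeta)=\mu(\xi_3)f'(\xi_3).$$
*Let $\eta=\eta(\zeta)$ be its second zero to the left of $\zeta$. Then $\eta\ge\xi_1$ and $0<g_\zeta'(\eta)<P$. Also $\eta<1.6$ if $m=1$, and $\eta<4.8$ if $m=2$.*

*Proof.* The zero $\eta$ exists because $Q\ge4\omega^2$ on $(0,x_+]$. Sturm's theorems give $\xi_1\le\eta\le x_+/\Lambda^2$, which proves the bounds on $\eta$. Since $g_{\xi_3}=f$, it suffices to show that $g_\zeta'(\eta)$ is nonincreasing in $\zeta$.

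Take any complex solution $F=Re^{i\Theta}$ of (7) with $\Theta'>0$. Then $\mu R^2\Theta'$ is constant, and every real solution is a multiple of some $R\sin(\Theta-\Theta_0)$. Hence $\Theta(\zeta)-\Theta(\eta)=2\pi$, and $\mu Rg_\zeta'$ has the same value at $\eta$ and at $\zeta$. Consequently
$$g_\zeta'(\eta)=\mu(\xi_3)f'(\xi_3)\,\frac{R(\zeta)}{\mu(\eta)R(\eta)}.$$
With $Z=F'/F+D/2$, this gives
$$\frac{d\log g_\zeta'(\eta)}{d\Theta(\zeta)}=\frac{\operatorname{Re}Z-D/2}{\operatorname{Im}Z}\bigg|_\zeta-\frac{\operatorname{Re}Z+D/2}{\operatorname{Im}Z}\bigg|_\eta. \tag{8}$$

To find the sign at a given $\zeta$, choose $F$ so that $Z=i\sqrt Q$ at $\eta$. We have $Z'=-Z^2-Q$. The flow of this equation consists of isometries of the hyperbolic upper half-plane, and its vector field vanishes at $i\sqrt Q$. So the distance from $Z$ to $i\sqrt Q$ grows no faster than the speed $\frac12|(\log Q)'|$ of the latter point. At $\zeta$ this distance is at most
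$$\log\frac{Q_*}{\sqrt{Q(\eta)Q(\zeta)}}.$$

For real $b$, the function $\operatorname{arsinh}\big((\operatorname{Re}Z+b)/\operatorname{Im}Z\big)$ is the signed distance to a vertical geodesic, so it is $1$-Lipschitz. Also
$$\operatorname{arsinh}\frac{D}{2\sqrt Q}=\log\frac{\beta}{\sqrt Q},\qquad \beta(x):=\sqrt{\lambda+x}+\frac{n-x}2 .$$
Thus the arsinh of the first fraction in (8) is at most $\log\big(Q_*/(\beta(\zeta)\sqrt{Q(\eta)})\big)$. The arsinh of the second equals $\log\big(\beta(\eta)/\sqrt{Q(\eta)}\big)$. So (8) is nonpositive if $\beta(\eta)\beta(\zeta)\ge Q_*$. This holds because $\beta$ is decreasing and
$$\beta(1.6)\beta(10.52)>44.6\quad(m=1),\qquad \beta(4.8)\beta(18.5)>86.9\quad(m=2).\qquad∎$$

## 5. The estimate from the wall

**Lemma 8.** *Suppose that $\gamma_a$ has a first zero $x_1\ge x_-$, and put $\alpha_1=\alpha(x_1)$. Then*
$$\sin\alpha_1\ge\frac{\sqrt{11}}6>0.5527\quad(m=1),\qquad \sin\alpha_1>0.344\quad(m=2).$$

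*Proof.* We work on the arc from the wall to the first zero, and improve an upper bound for $D$ in stages.

*A first bound.* On this arc $\varphi$ goes from $-\pi/2$ to $0$. If $D\le\bar D$ with $0<\bar D\le n$, then (6) bounds its $\tau$-length by
$$T(\bar D)=\int_0^{\pi/2}\frac{d\varphi}{\sqrt\lambda-\bar D\sin\varphi\cos\varphi}=\frac{\pi/2+\arcsin\big(\bar D/(2\sqrt\lambda)\big)}{\sqrt{\lambda-\bar D^2/4}}.$$
Hence $D\le n-x_-e^{-2T(\bar D)}$. For $m=1$, $T(7)<0.451$ gives $D\le6.54$. For $m=2$, $T(13)<0.449$ gives $D\le11.35$, and then $T(11.35)<0.366$ gives $D\le11.1$.

*Barriers.* Use $t=\cos6\theta=-w\in[0,1]$ as a coordinate on the arc. Suppose $D\le6d(t)$ with $d>0$. For a polynomial $k(t)>1$ put
$$S=\sqrt{k^2-1+t^2},\qquad A=(1-t^2)k_t+(m+1)tk.$$
We claim that if $A\ge dkS$ on $[0,1]$, then
$$\cos\alpha\le\frac{\sqrt{1-t^2}}{k(t)},\qquad x\ge x_-\exp\Big(-\int_0^t\frac{du}{3S(u)}\Big). \tag{9}$$

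Indeed, $c_0=\sqrt{1-t^2}/k$ satisfies $\sqrt{1-c_0^2}=S/k$ and
$$(c_0\sin^m6\theta)_\theta=\frac{6A}{k^2}\sin^m6\theta\ge6d\sqrt{1-c_0^2}\,\sin^m6\theta.$$
By (3), the function $(c-c_0)\sin^m6\theta$ is nonincreasing in $\theta$ wherever it is positive. It vanishes at $\theta=0$, so $c\le c_0$. Then $-t'=6\tan\alpha\cos\psi\ge6S$, and integration from the first zero gives the second inequality in (9).

We use four barriers. In each row $E\ge dk$ on $[0,1]$. The last column is a lower bound on $[0,1]$, obtained by expanding the polynomial $A^2-E^2S^2$.

| Row | $m$ | $d$ | $k$ | $E$ | $A^2-E^2S^2\ \ge$ |
|---|---|---|---|---|---|
| 1 | 1 | $1.09$ | $1.14+.69t$ | $dk$ | $.013+.157t+.761t^2-.503t^3-.359t^4$ |
| 2 | 2 | $1.85$ | $1.02+.58t$ | $dk$ | $.192-.828t+1.112t^2$ |
| 3 | 1 | $.988+.0435t$ | $1.2+.8t-.07t^2$ | $1.2+.8t$ | $(1-t)(.0064+.0128t+.25t^2)$ |
| 4 | 2 | $1.585+.17t$ | $1.065+.64t$ | $1.69+1.2t+.11t^2$ | $(1-t)(.026-.323t+1.726t^2)$ |

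In row 3, $E-dk=.0144-.0426t+.03436t^2+.003045t^3$, whose quadratic part has negative discriminant. In row 4, $E-dk$ has positive coefficients.

The last column is nonnegative on $[0,1]$. In row 1, the first three coefficients outweigh the last two. In rows 2 and 4, the quadratics have negative discriminant. Since $A>0$, we have $A\ge dkS$ in every row.

*Conclusion.* By the first bound, rows 1 and 2 apply. For $k=k_0+k_1t$ and $B=\sqrt{1+k_1^2}$,
$$\int_0^t\frac{du}{S(u)}=\frac1B\log\frac{S(t)+Bt+k_0k_1/B}{S(0)+k_0k_1/B}.$$
Since $S$ increases, the lower bound for $x$ in (9) is convex in $t$. Its value and slope at $t=\frac12$ are $0.9431\ldots$ and $-0.2606\ldots$ for $m=1$, and $2.9843\ldots$ and $-1.012\ldots$ for $m=2$. Its tangent line gives
$$x\ge1.072-0.261t\quad(m=1),\qquad x\ge3.49-1.02t\quad(m=2).$$
These are exactly the bounds $D\le6d$ of rows 3 and 4. Now (9) at $t=0$ gives $\cos\alpha_1\le1/1.2$ for $m=1$ and $\cos\alpha_1\le1/1.065$ for $m=2$, as required. ∎

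## 6. The estimate from infinity: proof of Proposition 2

Suppose that $\gamma_a$ has zeros $x_1<x_2<x_3$, has exactly two critical points, and is defined for all large $x$. Put $\alpha_j=\alpha(x_j)$. For $x>x_3$ we have $0<w<1$ and $0<v<6$. We will contradict Lemma 8.

### Step 1. Comparison with $f$ after the third zero

For $x>\max(x_3,\xi_3)$, equations (5) and (7) give
$$\big(\mu(vf-wf')\big)'=-\mu\big[\lambda(L-1)wf+(K-1)vf'\big]\le0.$$
Since $\mu(vf-wf')\to0$ at infinity, this quantity is nonnegative. It would be negative at $\xi_3$ if $x_3<\xi_3$. Hence
$$x_3\ge\xi_3>n,\qquad \frac vw\ge\frac{f'}f\quad\text{for }x>x_3.$$
In particular $w/f$ is nondecreasing there. Its limit is at most $1$, so $w\le f$.

The same inequality gives $\cos^2\varphi\ge\cos^2\varphi_f$. Since $D<0$ and $\sin\varphi\cos\varphi>0$, equation (6) shows that $\rho/\rho_f$ is nondecreasing. Now $\liminf v=0$, because $w$ is bounded and $w'\ge v$. As $\rho_f\to\sqrt\lambda$, it follows that $\rho\le\rho_f$ for $x\ge x_3$.

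Finally, $(\log(\mu\rho_f))'=D\sin^2\varphi_f\le0$ for $x\ge n$. Therefore
$$6\sin\alpha_3=\rho(x_3)\le\frac{\mu(\xi_3)f'(\xi_3)}{\mu(x_3)}. \tag{10}$$

### Step 2. The angle stays small

Let $b=12m-1$, so that $b>n$, and let $\bar f=(x-n)/(x+b)$. For $x\ge n$,
$$\bar f''+D\bar f'+\lambda\bar f=\lambda\,\frac{2x(b-x)+b(x-n)(x+b)}{(x+b)^3}\ge0.$$
So for $x>\xi_3$, the function $\mu(\bar f'f-\bar ff')$ increases to $0$. Thus $\bar f/f$ decreases to $1$, and $w\le f\le\bar f$ for $x\geq x_3$. Substituting this bound for $\sin\psi$ in (4) gives
$$\alpha'\ge(x-n)\Big(\tan\alpha-\sqrt{\frac m{x+3m-1}}\Big).$$
If the bracket were ever positive, it would increase from then on, and $\alpha$ would reach $\pi/2$ at a finite $x$. Hence
$$\tan^2\alpha\le\frac m{x+3m-1}\le\frac19\qquad\text{for }x\ge x_3. \tag{11}$$

### Step 3. The third zero satisfies $x_3\le x_+$

By (11), $K\le K_0:=\sqrt{10}/3$ for $x\ge x_3$. Since $L$ increases with $K$, also $\lambda LK_0\le\lambda+4$. By (5), the function $z=K_0v/w$ satisfies
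$$z'+z^2+Dz+\lambda+4\ge0.$$
For $x>x_+$, the function $\bar z=2x/(x-x_+)$ satisfies
$$\bar z'+\bar z^2+D\bar z+\lambda+4=\frac{(\lambda+2n+8)x-2x^2-(\lambda+4)x_+}{x-x_+}\le0,$$
because $(\lambda+2n+8)^2\le8(\lambda+4)x_+$.

If $x_3>x_+$, then $z$ starts from $+\infty$ at a point where $\bar z$ is finite. So $z\ge\bar z>2$ from then on, and $w$ is unbounded. This contradiction proves $x_3\le x_+$.

### Step 4. Comparison between the first and third zeros

Let $g=g_{x_3}$ and $\eta=\eta(x_3)$ be as in Lemma 7. For $x\le x_+$ we have $|D|<2\sqrt\lambda$, so both $\varphi$ and $\varphi_g$ are strictly increasing. Parametrize each solution by its angle $\varphi\in[0,2\pi]$, with $\varphi=2\pi$ at $x_3$. Write $x(\varphi)$ and $x_g(\varphi)$ for the two positions, and $D_g=n-x_g$.

By (6),
$$\frac{d\log x}{d\varphi}=\frac2{\sqrt\lambda\,\kappa+(n-x)\sin\varphi\cos\varphi},$$
and $x_g$ solves the same equation with $\kappa=1$. Comparison backward from $2\pi$ gives $x\ge x_g$, that is, $D\le D_g$. In particular $x_1\ge\eta>x_-$, so Lemma 8 applies.

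Put $r=\sqrt{1-Y^2}$, which equals $|\sin\alpha|$ at zeros of $\psi$. By (2), $(r^2)'=-2D\sin^2\alpha\cos^{2m}\psi$. We write this as
$$(\log r)'=-qD\cos^2\varphi.$$
For $m=1$ we have $r=\rho/6$ and $q=1$. For $m=2$, with $u=v/6$,
$$q=\frac{(1-w^2)(u^2+2w^2)}{(1-w^2)u^2+(2-w^2)w^2}\in[\cos^2\psi,\,1].$$
Define
$$\Phi(D,\kappa)=\frac{D\cos^2\varphi}{\sqrt\lambda\,\kappa+D\sin\varphi\cos\varphi},$$
which is nondecreasing in $D$. Then
$$\log\frac{\sin\alpha_1}{\sin\alpha_3}=\int_0^{2\pi}q\,\Phi(D,\kappa)\,d\varphi,\qquad \log\frac{g'(\eta)}{g'(x_3)}=\int_0^{2\pi}\Phi(D_g,1)\,d\varphi.$$
Inequality (10) says that $6\sin\alpha_3\le g'(x_3)$, and Lemma 7 gives $g'(\eta)<P$. Therefore
$$\log\frac{6\sin\alpha_1}{P}\le\int_0^{2\pi}I\,d\varphi,\qquad I:=q\,\Phi(D,\kappa)-\Phi(D_g,1). \tag{12}$$

Where $D\ge0$, we have $I\le0$. Where $D<0$, replace $D_g$ by $D$ and change variables to $\tau$:
$$I\,d\varphi\le|D|\cos^2\varphi\Big[1-q+\frac{\kappa-1}{1+D\sin\varphi\cos\varphi/\sqrt\lambda}\Big]d\tau\le1.12\,|D|\,(K-q)\,d\tau.$$
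Here we used $|D|\le x_+-n$ and
$$\frac{\cos^2\varphi}{1+D\sin\varphi\cos\varphi/\sqrt\lambda}\le\frac1{1-D^2/(4\lambda)}<1.12.$$
On this part of the curve $Y\ge Y(x_3)=\cos\alpha_3$. So by (11),
$$K-q\le\frac1Y-1\le\frac12\tan^2\alpha_3\le\frac m{2(x_3+3m-1)}.$$
Integrating $|D|\,d\tau$ from $x=n$ to $x=x_3$ gives
$$\int_0^{2\pi}\max(I,0)\,d\varphi\le0.28\,m\,\frac{x_3-n-n\log(x_3/n)}{x_3+3m-1}<\begin{cases}0.015,&m=1,\\0.022,&m=2.\end{cases} \tag{13}$$
For the last inequality, note that the quotient increases with $x_3$ and evaluate it at $x_+$.

For $m=2$, (12) and (13) give
$$\sin\alpha_1\le\frac{2.002}6\,e^{0.022}<0.342,$$
which contradicts Lemma 8.

### Step 5. The case $m=1$

Here we also use the negative contribution to (12) from $0\le\varphi\le\pi/4$. Recall that $q=1$, $\kappa=K$ and $\sqrt\lambda=6$.

On this interval $d\log x_g/d\varphi\le\frac13$, so $x_g\le1.6\,e^{\pi/12}<2.08$. Thus $\delta:=D_g/6$ lies in $[0.82,1]$, and
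$$-I\ge\Phi(D_g,1)-\Phi(D_g,K)\ge\frac{\delta\cos^2\varphi\,(1-\cos\alpha)}{(1+\delta\sin\varphi\cos\varphi)^2}\ge\frac{0.41\,r^2\cos^4\varphi}{(1+0.82\sin\varphi\cos\varphi)^2}.$$
The last step uses monotonicity in $\delta$ and $1-\cos\alpha\ge\frac12\sin^2\alpha\ge\frac12r^2\cos^2\varphi$.

Put $t=\tan\varphi$. Since $D\le6$,
$$-\frac{d\log r}{dt}\le\frac{\Phi(6,1)}{1+t^2}\le\frac1{1+t}.$$
So Lemma 8 gives $r^2\ge\frac{11}{36}(1+t)^{-2}$, and
$$-\int_0^{\pi/4}I\,d\varphi\ge0.41\cdot\frac{11}{36}\int_0^1\frac{dt}{(1+t)^2(1+t^2)(1+0.82t+t^2)^2}.$$
On $[0,1]$, comparison with the Taylor polynomials of degrees four and three gives
$$(1+t)^2(1+t^2)\le e^{2.2t},\qquad 1+0.82t+t^2\le e^{1.1t}.$$
Hence
$$-\int_0^{\pi/4}I\,d\varphi\ge0.41\cdot\frac{11}{36}\cdot\frac{1-e^{-4.4}}{4.4}>0.028.$$
Together with (12) and (13), this yields
$$\sin\alpha_1\le\frac{3.353}6\,e^{0.015-0.028}<0.552,$$
which contradicts Lemma 8. This proves Proposition 2 and completes the proof of the Theorem. ∎

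## References

[AL] U. Abresch, J. Langer, *The normalized curve shortening flow and homothetic solutions*, J. Differential Geom. 23 (1986).

[An] S. Angenent, *Shrinking doughnuts*, in Nonlinear Diffusion Equations and Their Equilibrium States 3, Birkhäuser, 1992.

[Br] S. Brendle, *Embedded self-similar shrinkers of genus 0*, Ann. of Math. 183 (2016), 715–728.

[CLW] Q.-M. Cheng, J. Lai, G. Wei, *Examples of compact embedded mean convex λ-hypersurfaces*, arXiv:2603.29371.

[DLMF] *NIST Digital Library of Mathematical Functions*, Chapters 5 and 13.

[Dr] G. Drugan, *An immersed $S^2$ self-shrinker*, Trans. Amer. Math. Soc. 367 (2015).

[DK] G. Drugan, S. Kleene, *Immersed self-shrinkers*, Trans. Amer. Math. Soc. 369 (2017).

[Hs1] W.-Y. Hsiang, *Generalized rotational hypersurfaces of constant mean curvature in the Euclidean spaces. I*, J. Differential Geom. 17 (1982).

[Hs2] W.-Y. Hsiang, *Minimal cones and the spherical Bernstein problem. I*, Ann. of Math. 118 (1983); *II*, Invent. Math. 74 (1983).

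[HL] W.-Y. Hsiang, H. B. Lawson, *Minimal submanifolds of low cohomogeneity*, J. Differential Geom. 5 (1971).

[Hu] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).

[KN] K. Kenmotsu, T. Nagasawa, *On the global existence of generalized rotational hypersurfaces with prescribed mean curvature in the Euclidean spaces. I*, arXiv:1307.3068.

[KM] S. Kleene, N. M. Møller, *Self-shrinkers with a rotational symmetry*, Trans. Amer. Math. Soc. 366 (2014).

[Mc] P. McGrath, *Closed mean curvature self-shrinking surfaces of generalized rotational type*, arXiv preprint, 2015.

[Na] T. Nagasawa, *On the global existence of generalized rotational hypersurfaces with prescribed mean curvature in the Euclidean spaces, II*, arXiv:1307.3082.

[QWZ] Z. Qin, T. Wang, X. Zhou, *Chern's spherical Bernstein problem in odd dimensions*, arXiv:2612.11652.

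[Ri] O. Riedler, *Closed embedded self-shrinkers of mean curvature flow*, arXiv:2207.04851.

[To] P. Tomter, *The spherical Bernstein problem in even dimensions and related problems*, Acta Math. 158 (1987).
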